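\documentclass[reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{thmA}{Theorem}
\renewcommand{\thethmA}{\Alph{thmA}}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{exam}[thm]{Example}

\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}
\renewcommand{\tilde}{\widetilde}
\renewcommand{\hat}{\widehat}
\newcommand{\cb}{\mathrm{cb}}
\newcommand{\WA}{\mathrm{WA}}
\newcommand{\WH}{\mathrm{WH}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\Sp}{Sp}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
We compute the weak Haagerup constant and the weak amenability constant of an arbitrary graph product of discrete groups. In particular, both approximation properties are preserved by free products, and the constant of a free product is the supremum of the constants of the factors.

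The result on free products also holds for von Neumann algebras, with faithful normal traces in the case of the weak Haagerup property and with arbitrary faithful normal states in the case of weak amenability.

Finally, we show that a relatively hyperbolic group has either property if and only if its peripheral subgroups do.
\end{abstract}

\title[Graph products and relatively hyperbolic groups]{The weak Haagerup property and weak amenability for graph products and relatively hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

Many weak forms of amenability ask for an approximation of the constant function $1$ by functions that are small at infinity. A discrete group $G$ is \emph{weakly amenable} if $1$ is the pointwise limit of a net of finitely supported functions with uniformly bounded Herz--Schur norms \cite{CH}. The best bound is denoted $\Lambda_\WA(G)$. Allowing functions in $C_0(G)$ instead, one obtains Knudby's \emph{weak Haagerup property} and the constant $\Lambda_\WH(G)$ \cite{K}. Each constant is $\infty$ when the corresponding property fails.

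The main theorems of \cite{K} are hereditary results. For groups they cover subgroups, quotients by compact subgroups, direct products, directed unions, extensions with amenable quotient, and lattices. There is a similar list for finite von Neumann algebras. Arhancet \cite{Ar} recently showed that Knudby's inequality for direct products of groups is an equality.

Free products are missing from these lists. For weak amenability, stability under free products is a well-known problem, recorded as open in \cite{V2} and \cite{DG}. Bo\.zejko and Picardello \cite{BP} treated amenable factors, and Ricard and Xu \cite{RX} treated factors with $\Lambda_\WA=1$. The latter result was extended to graph products by Reckwerdt \cite{Re}, and Das and Ghosh \cite{DG} proved the analogue for $\Lambda_\WH=1$. There are operator algebraic versions in \cite{RX} and \cite{Bor}, again for constant $1$, and under additional assumptions on the approximating maps.

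In another direction, Ozawa \cite{O} proved that hyperbolic groups are weakly amenable. Guentner, Reckwerdt and Tessera \cite{GRT} extended this to groups that are hyperbolic relative to subgroups of polynomial growth, and Vergara \cite{V1} deduced that the free product of an amenable group and a hyperbolic group is weakly amenable.

The difficulty with a constant $C>1$ is that the natural estimate for a product of multipliers on words of length $n$ grows like $C^n$. We show that, after a suitable averaging of the multipliers, one pays the constant only once. This removes the restrictions on the factors and on the peripheral subgroups.

\section{Main results}

Throughout, $\Lambda$ stands for either $\Lambda_\WH$ or $\Lambda_\WA$. Let $\Gamma$ be a simple graph, finite or infinite. The \emph{graph product} of groups $(G_v)_{v\in\Gamma}$ is their free product modulo the relations making $G_v$ and $G_w$ commute whenever $v$ and $w$ are adjacent. A \emph{clique} is a finite set of pairwise adjacent vertices, and $\sup_I$ denotes the supremum over all cliques $I$ of $\Gamma$.

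\begin{thmA}\label{thm:A}
If $G$ is the graph product of discrete groups $(G_v)_{v\in\Gamma}$, then
$$
\Lambda(G)=\sup_I\prod_{v\in I}\Lambda(G_v).
$$
In particular, for every family of discrete groups,
$$
\Lambda_\WH(\ast_v G_v)=\sup_v\Lambda_\WH(G_v)
\quad\text{and}\quad
\Lambda_\WA(\ast_v G_v)=\sup_v\Lambda_\WA(G_v).
$$
\end{thmA}

We deduce this from a theorem on graph products of von Neumann algebras in the sense of Caspers and Fima \cite{CF}.

\begin{thmA}\label{thm:B}
Let $M$ be the graph product of von Neumann algebras $(M_v)_{v\in\Gamma}$ with respect to faithful normal states $\phi_v$.
\begin{enumerate}
\item We have $\Lambda_\WA(M)=\sup_I\prod_{v\in I}\Lambda_\WA(M_v)$.
\item If the states are traces, then
$$
\sup_I\Lambda_\WH\Big(\overline{\bigotimes_{v\in I}}\,M_v\Big)
\leq\Lambda_\WH(M)\leq\sup_I\prod_{v\in I}\Lambda_\WH(M_v).
$$
\end{enumerate}
In both cases, the free product satisfies $\Lambda(\ast_v(M_v,\phi_v))=\sup_v\Lambda(M_v)$.
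\end{thmA}

The two bounds in (2) agree for free products and for group von Neumann algebras. Whether they always agree is equivalent to the question in \cite[Section~8]{K} of whether $\Lambda_\WH$ is multiplicative for tensor products. We do not settle that question.

\begin{thmA}\label{thm:C}
Let $G$ be hyperbolic relative to subgroups $H_1,\dots,H_p$. Then $G$ has the weak Haagerup property (respectively, is weakly amenable) if and only if the same holds for every $H_i$. More precisely,
$$
\max_i\Lambda(H_i)\leq\Lambda(G)\leq\kappa\max_i\Lambda(H_i),
$$
where $\kappa<\infty$ depends only on the coned-off Cayley graph.
\end{thmA}

The number $\kappa$ cannot be replaced by a universal constant (see Section~\ref{sec:examples}). Theorems~\ref{thm:A} and~\ref{thm:B} are proved in Section~\ref{sec:graph}, using the averaging argument of Section~\ref{sec:admissible}. The proof of Theorem~\ref{thm:C} in Section~\ref{sec:relhyp} can be read independently.

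\section{Preliminaries}

General references are \cite[Chapter~12 and Appendices~B,~D]{BO} and \cite{T}.

The \emph{Schur norm} $\|k\|_S$ of a kernel $k:Y\times Y\to\C$ is the least $C$ for which there is a Hilbert space factorization
$$
k(x,y)=\la\xi(x),\eta(y)\ra,\qquad \|\xi(x)\|^2\leq C,\quad\|\eta(y)\|^2\leq C.
$$
It is submultiplicative, and it is the supremum of the norms of the restrictions to finite subsets of $Y$. Setting $k$ to zero outside a rectangle does not increase the norm. Taking direct sums of factorizations gives the following.
\begin{itemize}
\item The norm of a block diagonal kernel is the supremum of the norms of its blocks.
\item If $N$ kernels of norm at most $C$ are supported on disjoint sets of rows (or of columns), then their sum has norm at most $C\sqrt N$.
\item If $k$ has at most $j$ distinct columns (or rows), then $\|k\|_S\leq j\|k\|_\infty$.
\end{itemize}
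The \emph{Herz--Schur norm} $\|u\|_{B_2}$ of $u:G\to\C$ is the Schur norm of $(x,y)\mapsto u(y^{-1}x)$. If $\Lambda(G)<C$, the approximating functions can be chosen of norm at most $C$ and equal to $1$ on a given finite set, by adding a small finitely supported correction.

Let $M$ be a von Neumann algebra with a faithful normal state $\phi$, acting on its GNS space $\mc H$ with cyclic vector $\Omega$. For $T:M\to M$ we write $\tilde T$ for the bounded extension to $\mc H$ of $a\Omega\mapsto T(a)\Omega$, if it exists. The constant $\Lambda_\WA(M)$ is the infimum of those $C$ for which $\id_M$ is a point-ultraweak limit of normal finite rank maps $T$ with $\|T\|_\cb\leq C$. When $\phi$ is a trace, $\Lambda_\WH(M)$ is defined in the same way, with ``finite rank'' replaced by the condition that $\tilde T$ exists and is compact and self-adjoint. In that case $\|\tilde T\|\leq\|T\|$ by \cite[Proposition~7.1]{K}. Whenever $\Lambda=\Lambda_\WH$, all given states are assumed to be traces.

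We use three known facts.
\begin{enumerate}
\item[(F1)] $\Lambda(G)=\Lambda(L(G))$ for discrete groups (\cite[Theorem~B]{K}, \cite[Section~12.3]{BO}).
\item[(F2)] $\Lambda$ does not increase on passing to a subgroup, or to the range of a normal state-preserving conditional expectation (\cite{K}, \cite{BO}).
\item[(F3)] $\Lambda(G\times H)=\Lambda(G)\Lambda(H)$ (\cite[Corollary~1.5]{CH}, \cite[Theorem~1.1]{Ar}), and $\Lambda_\WA(M\bar\otimes N)=\Lambda_\WA(M)\Lambda_\WA(N)$ (\cite[Theorem~4.1]{SS}).
\end{enumerate}
The last two are needed only for lower bounds.

For $K:M\to B(\mc H)$ and a positive $B\in B(\mc H)$, we write $K\prec B$ if
$$
K(a)=V^*\pi(a)W,\qquad V^*V\leq B,\quad W^*W\leq B,
$$
for some normal representation $\pi$ of $M$. If $K$ is normal and completely bounded, then $K\prec\|K\|_\cb1$. This follows from the factorization theorem for completely bounded maps by passing to the normal part of the representation. If $K$ is normal and completely positive, then $K\prec K(1)$. Finally, $K\prec B$ and $K'\prec B'$ imply
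$$
K+K'\prec B+B',\qquad zK\prec|z|B,\qquad RK(\cdot)R^*\prec RBR^*
$$
for $z\in\C$ and $R\in B(\mc H)$.

\section{Admissible maps}\label{sec:admissible}

Let $(M,\phi)$ be as above, and let $P$ be the projection onto $\C\Omega$. For any projection $p$ we put $p^\perp=1-p$. The following strengthening of the condition $\|T\|_\cb\leq C$ is the one that behaves well in graph products.

\begin{defi}\label{defi:admissible}
Let $C\geq1$. A unital map $T:M\to M$ is \emph{$C$-admissible} if
$$
T(a)=V_0^*aW_0+V_1^*\pi(a)W_1,\qquad a\in M,
$$
where $\pi$ is a normal representation on a Hilbert space $\mc L$, the operators $V_0,W_0\in B(\mc H)$ are contractions fixing $\Omega$, and $V_1,W_1:\mc H\to\mc L$ satisfy
$$
V_1^*V_1\leq C(1-V_0^*V_0),\qquad W_1^*W_1\leq C(1-W_0^*W_0).
$$
\end{defi}

In this situation $V_0^*$ and $W_0^*$ also fix $\Omega$, and $V_1\Omega=W_1\Omega=0$. Hence $\phi\circ T=\phi$ and $\tilde T=V_0^*$.

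\begin{exam}\label{exam:theta}
For $|z|<1$ put $\Theta_z(a)=za+(1-z)\phi(a)1$ and $R_z=P+zP^\perp$. Then
\begin{equation}\label{eq:theta}
\Theta_z(a)-R_zaR_z=(1-z)\big(zP^\perp aP^\perp+\phi(a)P^\perp\big).
\end{equation}
The right-hand side is $\prec|1-z|(1+|z|)P^\perp$, and $1-R_z^*R_z=(1-|z|^2)P^\perp$. So $\Theta_z$ is admissible with constant $|1-z|/(1-|z|)$, which is $1$ for $0\leq z<1$.
\end{exam}

Let $\mc C(M)$ be the real vector space of normal completely bounded maps $T:M\to M$ such that $T(a^*)=T(a)^*$, the operator $\tilde T$ exists, and
\begin{itemize}
\item $T$ has finite rank, if $\Lambda=\Lambda_\WA$;
\item $\tilde T$ is compact and self-adjoint, if $\Lambda=\Lambda_\WH$.
\end{itemize}
We obtain admissible maps in $\mc C(M)$ by averaging maps that live on widely separated scales. The method resembles the construction of quasicentral approximate units \cite{Arv}.

\begin{prop}\label{prop:average}
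If $\Lambda(M)<C$, there is a net of $C$-admissible maps $T\in\mc C(M)$ such that $\|\tilde TP^\perp\|<1$ and $\tilde T\to1$ strongly.
\end{prop}

\begin{proof}
Fix $\Lambda(M)<C_0<C$. By Lemma~\ref{lem:normalize} there are $b<\infty$ and a net of unital, $\phi$-preserving maps $T_\alpha\in\mc C(M)$ such that $\|T_\alpha\|_\cb\leq C_0$, $\|\tilde T_\alpha\|\leq b$, $\tilde T_\alpha\to1$ $*$-strongly, and $\|\omega\circ T_\alpha-\omega\|\to0$ for all $\omega\in M_*$.

Let $p\in B(\mc H)$ be a finite rank projection. The last condition gives
$$
\|p(T_\alpha-\id)(\cdot)p\|_\cb\to0.
$$
Also, for fixed $\alpha$, we have $\|q^\perp T_\alpha(\cdot)p\|_\cb\to0$ as $q$ increases through the finite rank projections. To see this, it suffices to consider the maps $a\mapsto q^\perp T_\alpha(a)\xi\in B(\C,\mc H)$ for $\xi$ in the dense subspace $M'\Omega$. For $\xi=x'\Omega$ this map is $a\mapsto q^\perp x'\tilde T_\alpha a\Omega$. Its completely bounded norm is at most $\|q^\perp x'\tilde T_\alpha\|$, which tends to $0$ by compactness.

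Fix an index $\alpha_0$, a number $0<r<1$ and an integer $N$. We can now choose alternately maps $T_1,\dots,T_N$ from the net beyond $\alpha_0$ and finite rank projections $P=p_0\leq p_1\leq\dots\leq p_N$ such that, with $S_n=\tilde T_n$, all of
\begin{gather*}
\|p_{n-1}(T_n-\id)(\cdot)p_{n-1}\|_\cb,\qquad\|(S_n-1)p_{n-1}\|,\qquad\|p_{n-1}(S_n-1)\|,\\
\|p_n^\perp T_n(\cdot)p_{n-1}\|_\cb,\qquad\|p_n^\perp S_n\|,\qquad\|S_np_n^\perp\|
\end{gather*}
are at most $1/N$. Since $T_n$ preserves adjoints, also $\|p_{n-1}T_n(\cdot)p_n^\perp\|_\cb\leq1/N$. Put
$$
e_n=p_n-p_{n-1},\qquad T=\frac1N\sum_{n=1}^NT_n,\qquad S=\tilde T,\qquad D=\frac1N\sum_{n=1}^Np_{n-1}.
$$
We have $\|S_n-p_{n-1}-e_nS_ne_n\|\leq4/N$. As the $e_n$ are mutually orthogonal,
\begin{equation}\label{eq:SD}
\|S-D\|\leq(b+4)/N.
\end{equation}
Similarly, up to a map of completely bounded norm at most $3/N$, the map $T_n$ equals
$$
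a\mapsto p_{n-1}ap_{n-1}+p_n^\perp T_n(a)p_n^\perp+e_nT_n(a)+e_n^\perp T_n(a)e_n.
$$
By orthogonality, the average over $n$ of each of the last two terms has completely bounded norm at most $C_0/\sqrt N$. Together with \eqref{eq:SD} this shows that $K(a)=T(a)-SaS^*$ has the form
$$
K(a)=\frac1N\sum_n(p_{n-1}-D)a(p_{n-1}-D)+\frac1N\sum_np_n^\perp T_n(a)p_n^\perp+F(a),
$$
where $F$ is normal and $\|F\|_\cb=O(N^{-1/2})$. The first average is $\prec D-D^2$, and the second is $\prec C_0(1-D)$. Since $C_0\geq1$ and $0\leq D\leq1$,
$$
D-D^2+C_0(1-D)\leq C_0(1-D^2).
$$
Using \eqref{eq:SD} again, we get $K\prec C_0(1-SS^*)+\epsilon_N1$, where $\epsilon_N\to0$ depends only on $N$, $b$ and $C_0$.

Both $S$ and $S^*$ fix $\Omega$. Thus $K(a)\Omega=0$, and since $K$ preserves adjoints, $K=P^\perp K(\cdot)P^\perp$. It follows that
$$
K\prec C_0(1-SS^*)+\epsilon_NP^\perp.
$$
To absorb the error, let $T'=\Theta_r\circ T\in\mc C(M)$ and $S'=\tilde{T'}=R_rS$. By \eqref{eq:theta},
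\begin{align*}
T'(a)-S'aS'^*&=(1-r)\big(rP^\perp T(a)P^\perp+\phi(a)P^\perp\big)+r^2K(a)\\
&\prec C_0(1-r^2)P^\perp+C_0r^2(1-SS^*)+\epsilon_NP^\perp\\
&=C_0(1-S'S'^*)+\epsilon_NP^\perp.
\end{align*}
Take $N$ so large that $r(1+(b+4)/N)\leq\sqrt r$ and $\epsilon_N\leq(C-C_0)(1-r)$. Then $\|S'P^\perp\|\leq\sqrt r$, so $1-S'S'^*\geq(1-r)P^\perp$, and the last line is at most $C(1-S'S'^*)$. Hence $T'$ is $C$-admissible with $V_0=W_0=S'^*$. Finally, $S'\to1$ strongly as $\alpha_0\to\infty$ and $r\to1$.
\end{proof}

\section{Hereditary properties I: graph products}\label{sec:graph}

We recall the construction in \cite[Section~2]{CF}. Write $u\sim v$ for adjacency in $\Gamma$. A word $w=w_1\cdots w_n$ in the vertices is \emph{reduced} if between any two occurrences of a vertex $v$ there is a letter that is neither equal nor adjacent to $v$. Reduced words are identified when they differ by interchanges of consecutive letters that are adjacent in $\Gamma$.

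The positions of $w$ carry a partial order $\leq_w$, generated by declaring $i<_wj$ when $i<j$ and $w_i\not\sim w_j$. The interchanges respect this order, and the letters in an antichain are distinct and form a clique. The word $vw$ is reduced exactly when no minimal position of $w$ has the letter $v$. Adding or deleting a minimal position does not change the order among the other positions.

Given Hilbert spaces $\mc H_v$ with unit vectors $\Omega_v$, put $\mc H_v^\circ=\mc H_v\ominus\C\Omega_v$ and
$$
\mc F=\bigoplus_{w\text{ reduced}}\mc F_w,\qquad
\mc F_w=\mc H^\circ_{w_1}\otimes\dots\otimes\mc H^\circ_{w_n},\qquad \mc F_\emptyset=\C\Omega.
$$
There is a natural identification $\mc F=\mc H_v\otimes\mc F(v)$, where $\mc F(v)$ is the sum of the $\mc F_w$ with $vw$ reduced. Through it, $B(\mc H_v)$ acts on $\mc F$. If $\mc H_v$ is the GNS space of $(M_v,\phi_v)$, the \emph{graph product} $M$ is the von Neumann algebra on $\mc F$ generated by the $M_v$.

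We need the following basic properties from \cite{CF}. The vector $\Omega$ is cyclic and separating for $M$, and it is tracial if all $\phi_v$ are traces. A \emph{reduced product} is an operator $a_1\cdots a_n$ with $a_i\in\ker\phi_{w_i}$ and $w$ reduced. It sends $\Omega$ to $a_1\Omega_{w_1}\otimes\dots\otimes a_n\Omega_{w_n}$. The reduced products and $1$ span an ultraweakly dense $*$-subalgebra $M_0$. The algebras in a clique generate their tensor product, which is the range of a normal state-preserving conditional expectation. A graph without edges gives the free product. The graph product of the algebras $L(G_v)$ with their canonical traces is the von Neumann algebra of the graph product of the $G_v$.

The next proof starts from a dilation, as in the completely positive case treated in \cite{CF}. Here the resulting operators are unbounded, and the main point is to replace them by bounded ones.

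\begin{prop}\label{prop:product}
Suppose that $T_v:M_v\to M_v$ is $C_v$-admissible for each $v$, and that $C=\sup_I\prod_{v\in I}C_v<\infty$. Then there is a normal unital map $T_\Gamma:M\to M$ with $\|T_\Gamma\|_\cb\leq C$ such that
$$
T_\Gamma(a_1\cdots a_n)=T_{w_1}(a_1)\cdots T_{w_n}(a_n)
$$
for all reduced products.
\end{prop}

\begin{proof}
Take $\pi_v,\mc L_v,V_{v,0},V_{v,1},W_{v,0},W_{v,1}$ as in Definition~\ref{defi:admissible}. Let $\mc K_v=\mc H_v\oplus\mc L_v$ and $\rho_v=\id\oplus\pi_v$. Define $V_v,W_v:\mc H_v\to\mc K_v$ by $V_v\xi=V_{v,0}\xi\oplus V_{v,1}\xi$ and $W_v\xi=W_{v,0}\xi\oplus W_{v,1}\xi$. These operators fix $\Omega_v$, map $\mc H_v^\circ$ into $\mc K_v^\circ$, and satisfy
$$
V_v^*\rho_v(a)W_v=T_v(a),\qquad V_v^*W_v=1.
$$
Let $\mc G=\bigoplus_w\mc G_w\supseteq\mc F$ be the space built from the $(\mc K_v,\Omega_v)$.

After enlarging $\mc L_v$, we may assume that $\pi_v$ is a multiple of the standard representation, and that $(\mc K_v,\Omega_v)$ is the GNS space of $M_v\bar\otimes L(Z_v)$ for some discrete group $Z_v$. Then $\Omega$ is separating for the von Neumann algebra on $\mc G$ generated by the $\rho_v(M_v)$. Restriction to $\mc F$ is therefore an isomorphism of this algebra onto $M$. Its inverse $\rho$ is a normal representation of $M$ on $\mc G$.

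In Steps 1 and 2 we work on the algebraic direct sums of the spaces $\mc F_w$ and $\mc G_w$, and adjoints are taken summand by summand.

\emph{Step 1.} Let $\mathbf V$ and $\mathbf W$ act on $\mc F_w$ as $\bigotimes_iV_{w_i}$ and $\bigotimes_iW_{w_i}$. We claim that for reduced products
\begin{equation}\label{eq:dilation}
\mathbf V^*\rho(a_1\cdots a_n)\mathbf W=T_{w_1}(a_1)\cdots T_{w_n}(a_n).
\end{equation}
Consider a reduced word $y$, a minimal position $i$ with $y_i=v$, and a position $j\geq_yi$. Replacing the $j$th tensor factor of $\mc G_y$ by $\ker V_{y_j}^*\subseteq\mc K_{y_j}^\circ$ gives a subspace of $\mc G_y$. Let $\mc N_v$ be the linear span of all these subspaces. Clearly $\mathbf V^*\mc N_v=0$.

Let $u\neq v$ and $a\in\ker\phi_u$. If $u\sim v$, then $\rho(a)$ adds, deletes or alters a minimal tensor factor with letter $u$. This leaves $i$ minimal and does not touch position $j$, so $\rho(a)\mc N_v\subseteq\mc N_v$. If $u\not\sim v$, then $y$ has no minimal position with letter $u$, and $\rho(a)$ adds such a position below $i$. So $\rho(a)\mc N_v\subseteq\mc N_u$. By induction on $k$ we get
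\begin{equation}\label{eq:null}
\mathbf V^*\rho(a_1\cdots a_k)\mc N_v=0\quad\text{whenever }w_1\cdots w_kv\text{ is reduced}.
\end{equation}
Indeed, one applies the induction hypothesis to $w_1\cdots w_{k-1}v$ if $w_k\sim v$, and to $w_1\cdots w_{k-1}w_k$ otherwise.

For $a\in M_v$ we have, on $\mc H_v\otimes\mc F(v)$,
$$
\rho(a)\mathbf W-\mathbf WT_v(a)=\big(\rho_v(a)W_v-W_vT_v(a)\big)\otimes\mathbf W.
$$
The first tensor factor takes values in $\ker V_v^*$, so this operator takes values in $\mc N_v$. By \eqref{eq:null} we may therefore replace $\rho(a_n)\mathbf W$ by $\mathbf WT_{w_n}(a_n)$ on the left of \eqref{eq:dilation}. Since $\mathbf V^*\mathbf W=1$, the claim follows by induction.

\emph{Step 2.} Fix $w$. For a possibly empty antichain $A$ of positions, let $A^+$ be the set of positions strictly above some element of $A$, and let $A^-$ be the complement of $A\cup A^+$. For commuting operators $x_i$ we have
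\begin{equation}\label{eq:antichain}
\sum_A\ \prod_{i\in A^-}x_i\prod_{i\in A}(1-x_i)=1.
\end{equation}
To see this, expand $\prod_i(x_i+(1-x_i))$ and group the terms by the minimal elements of the set of positions at which $1-x_i$ is chosen. Taking $x_i$ to be the projection onto $\mc H^\circ_{w_i}$ in the $i$th factor gives
$$
\mc G_w=\bigoplus_A\mc G_{w,A},\qquad
\mc G_{w,A}=\bigotimes_{i\in A^-}\mc H^\circ_{w_i}\otimes\bigotimes_{i\in A}\mc L_{w_i}\otimes\bigotimes_{i\in A^+}\mc K^\circ_{w_i}.
$$
For a family $Y$ of operators $Y_v\in B(\mc K_v^\circ)$, let $\Delta(Y)$ act on $\mc G_{w,A}$ by $Y_{w_i}$ at the positions $i\in A^+$ and trivially at the others.

The operator $\Delta(Y)$ commutes with $\rho(M_0)$. Indeed, for $a\in M_v$ the operator $\rho_v(a)$ preserves both $\mc H_v$ and $\mc L_v$. So, apart from a scalar term, $\rho(a)$ either acts inside a factor $\mc L_v$ at a position of $A$, or adds, deletes or alters a factor $\mc H_v^\circ$ at a minimal position in $A^-$. None of these operations changes $A$, $A^+$ or the factors in $A^+$.

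Let $\iota_v:\mc H_v^\circ\to\mc K_v^\circ$ be the inclusion. Define $\hat W:\mc F_w\to\mc G_w$ to have the component
$$
\bigotimes_{i\in A^-}W_{w_i,0}\otimes\bigotimes_{i\in A}W_{w_i,1}\otimes\bigotimes_{i\in A^+}\iota_{w_i}
$$
in $\mc G_{w,A}$, and define $\hat V$ likewise. Then $\mathbf W=\Delta(W\iota^*)\hat W$ and $\mathbf V=\Delta(V\iota^*)\hat V$. Since $V_v^*W_v=1$, we obtain for $x\in M_0$
\begin{equation}\label{eq:hat}
\mathbf V^*\rho(x)\mathbf W=\hat V^*\rho(x)\Delta(\iota\iota^*)\hat W=\hat V^*\rho(x)\hat W.
\end{equation}

\emph{Step 3.} Let $x_i$ be the operator $W_{w_i,0}^*W_{w_i,0}$ in the $i$th factor of $\mc F_w$. By admissibility and \eqref{eq:antichain},
$$
\hat W^*\hat W|_{\mc F_w}\leq\sum_A\ \prod_{i\in A^-}x_i\prod_{i\in A}C_{w_i}(1-x_i)\leq C,
$$
because the letters in an antichain form a clique. The same holds for $\hat V$. Hence $T_\Gamma=\hat V^*\rho(\cdot)\hat W$ is normal with $\|T_\Gamma\|_\cb\leq C$. By \eqref{eq:dilation} and \eqref{eq:hat} it has the required values on $M_0$, and so it maps $M$ into $M$.
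\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
The lower bounds follow from (F2) and (F3). For the upper bounds, suppose $\sup_I\prod_{v\in I}\Lambda(M_v)<C$, and let $F$ be a finite set of vertices. Choose $C_v>\Lambda(M_v)$ for $v\in F$ such that $\prod_{v\in I}C_v\leq C$ for all cliques $I\subseteq F$. For $v\in F$ let $T_v$ be a $C_v$-admissible map from Proposition~\ref{prop:average}. For $v\notin F$ let $T_v=\Theta_0$, which is $1$-admissible.

By Proposition~\ref{prop:product}, $\|T_\Gamma\|_\cb\leq C$. The contraction $\tilde T_\Gamma$ acts on $\mc F_w$ as $\bigotimes_i\tilde T_{w_i}$, so it tends strongly to $1$ as $F$ increases and the $T_v$ run through their nets. Since $\Omega$ is separating and the maps are uniformly bounded, $T_\Gamma\to\id$ point-ultraweakly.

(2) Let $\theta=\max_{v\in F}\|\tilde T_v|_{\mc H_v^\circ}\|<1$. On words of length $n$, the operator $\tilde T_\Gamma$ has finitely many nonzero blocks. These are compact, self-adjoint and of norm at most $\theta^n$. So $\tilde T_\Gamma$ is compact and self-adjoint, and $\Lambda_\WH(M)\leq C$.

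(1) We cut off by word length, as in \cite{H} and \cite{RX}. Let $\Phi_z$ be the graph product of the maps $\Theta_z$ for $v\in F$ and $\Theta_0$ for $v\notin F$. By Example~\ref{exam:theta} and Proposition~\ref{prop:product},
$$
\|\Phi_z\|_\cb\leq\big(|1-z|/(1-|z|)\big)^{|F|}.
$$
Let $Q_n$ be the projection of $\mc F$ onto words of length $n$. The operator $Q_n\tilde T_\Gamma$ has finite rank and range in $M_0\Omega$. Hence $T^{(n)}(x)\Omega=Q_n\tilde T_\Gamma x\Omega$ defines a normal finite rank map $T^{(n)}$ on $M$. For $x\in M_0$ we have $\Phi_z(T_\Gamma(x))=\sum_nz^nT^{(n)}(x)$, a finite sum. Cauchy's formula and Kaplansky's density theorem give
$$
\|T^{(n)}\|_\cb\leq Cs^{-n}\big(2/(1-s)\big)^{|F|},\qquad0<s<1.
$$
Thus, for $0<r<1$, the series $\sum_nr^nT^{(n)}$ converges in completely bounded norm. By normality its sum is $\Phi_r\circ T_\Gamma$, which has completely bounded norm at most $C$ and tends point-ultraweakly to $T_\Gamma$ as $r\to1$. The partial sums show that $\Lambda_\WA(M)\leq C$.
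\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
The upper bound follows from Theorem~\ref{thm:B} and (F1). The lower bound follows from (F2) and (F3), since $G$ contains $\prod_{v\in I}G_v$ for each clique $I$.
\end{proof}

\section{Hereditary properties II: relatively hyperbolic groups}\label{sec:relhyp}

Let $H_1,\dots,H_p$ be subgroups of $G$, and let $\Sigma\subseteq G\setminus\{e\}$ be finite and symmetric. The \emph{coned-off Cayley graph} $X$ has vertex set $G\sqcup\bigsqcup_iG/H_i$ and edges $\{g,gs\}$ and $\{g,gH_i\}$, where $g\in G$ and $s\in\Sigma$. The cosets are called \emph{cone vertices}. The group $G$ is \emph{hyperbolic relative to} $H_1,\dots,H_p$ if, for some $\Sigma$, the graph $X$ is connected, hyperbolic and \emph{fine}. Fine means that each edge lies in only finitely many circuits of any given length. See \cite{Bow} and \cite{Hr} for equivalent definitions.

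Let $d$ be the metric of $X$, put $|x|=d(e,x)$, and let $\mc B_R=\{x\in G\mid|x|\leq R\}$. This set is usually infinite. We first reduce the estimation of Schur norms to these balls. The inclusion--exclusion argument is adapted from Ozawa \cite{O}, and trace class Hankel matrices are used as in \cite{HSS}.

\begin{prop}\label{prop:cutoff}
There are $\kappa<\infty$, depending only on $X$, and a sequence of finitely supported functions $f:\{0,1,2,\dots\}\to[0,1]$ tending pointwise to $1$ with the following property. For each $f$ there is $R$ such that every left-invariant kernel $U$ on $G$ satisfies
$$
\|(f\circ d)\,U\|_S\leq\kappa\,\|U|_{\mc B_R\times\mc B_R}\|_S.
$$
\end{prop}

\begin{proof}
For $0<r<1$ choose an integer $J$ with $r^J\leq1-r$ and $\sum_{n>2J}(n+1)r^{n/2}\leq1$. Put $f(n)=\sum_{j=n}^J(1-r)r^j$. Then $f\to1$ pointwise as $r\to1$.

The matrix $[(1-r)r^{(k+l)/2}]_{k,l\geq0}$ has trace norm $1$. Deleting the antidiagonals with $k+l>2J$ leaves a matrix of trace norm at most $2$. So there are vectors $\xi_k,\eta_k$ for $k\in\Z$, zero unless $0\leq k\leq2J$, with $\sum\|\xi_k\|^2\leq2$, $\sum\|\eta_k\|^2\leq2$ and
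$$
\la\xi_k,\eta_l\ra=(1-r)r^{(k+l)/2}1_{k+l\leq2J},\qquad k,l\geq0.
$$
Let $c$, $m$, $A_t(x)$ and $B_t(y)$ be as in Lemma~\ref{lem:sets}. The sets $A_t(x)$ and $B_t(y)$ meet exactly when $t\leq|x|+|y|-d(x,y)$, and in that case $t\leq2\min\{|x|,|y|\}$. Hence
\begin{align*}
f(d(x,y))&=\sum_{t\leq|x|+|y|-d(x,y)}\la\xi_{2|x|-t},\eta_{2|y|-t}\ra\\
&=\sum_{t\in\Z}\sum_{E\neq\emptyset}(-1)^{|E|+1}\big\la1_{E\subseteq A_t(x)}\xi_{2|x|-t},\,1_{E\subseteq B_t(y)}\eta_{2|y|-t}\big\ra,
\end{align*}
where $E$ runs over finite subsets of $X\times\Z$.

Fix $(t,E)$ and an element $(w,i)\in E$. By Lemma~\ref{lem:sets}~(2), the two vectors in the $(t,E)$ term vanish unless $d(x,w)\leq J+c$ and $d(y,w)\leq J+c$, respectively. They are therefore supported in a single left translate of $\mc B_R$, where $R=J+c+1$. Tensor them with an optimal factorization of $U$ on that translate, and take the direct sum over $(t,E)$. This is a factorization of $(f\circ d)U$. Since $A_t(x)$ and $B_t(y)$ have at most $2^m$ subsets, it gives the assertion with $\kappa=2^{m+1}$.
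\end{proof}

\begin{lem}\label{lem:perturb}
Let $Y$ be a set with a base point $e$. Let $(\pr_v)$ be a finite family of maps on $Y$ such that, for each $x\in Y$, we have $\pr_v(x)\neq\pr_v(e)$ for at most $m$ indices $v$. Let $k_v$ and $k_v'$ be kernels that depend only on $(\pr_v(x),\pr_v(y))$ and equal $1$ at $(e,e)$. If $\|k_v\|_S\leq C$ and $\|k_v-k_v'\|_S\leq\epsilon$ for all $v$, where $C\geq1$ and $0<\epsilon\leq1$, then
$$
\Big\|\prod_vk_v-\prod_vk_v'\Big\|_S\leq2\epsilon\big(3(C+1)^2\big)^m.
$$
\end{lem}

\begin{proof}
For $|z|\leq1$ let $h_v=k_v+z(k_v'-k_v)/\epsilon$, so that $\|h_v\|_S\leq C+1$. The kernel $h_v(x,y)-h_v(x,e)h_v(e,y)$ has norm at most $2(C+1)^2$, and it vanishes if $\pr_v(x)$ or $\pr_v(y)$ equals $\pr_v(e)$. So $h_v$ has a factorization by vectors of squared norm at most $3(C+1)^2$, which are unit vectors at all $x$ with $\pr_v(x)=\pr_v(e)$. Taking tensor products, we get $\|\prod_vh_v\|_S\leq(3(C+1)^2)^m$. Now apply the Schwarz lemma to the polynomial $z\mapsto\prod_vh_v-\prod_vk_v$ at $z=\epsilon$.
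\end{proof}

For a cone vertex $v$ and $x\in G$, let $\pr_v(x)\subseteq v$ be the set of neighbours of $v$ that lie on a geodesic from $v$ to $x$. By Lemma~\ref{lem:projection}~(1), there are finite symmetric sets $F_i\subseteq H_i$ containing $e$ such that for $v\in G/H_i$,
\begin{equation}\label{eq:angle}
\pr_v(y)^{-1}\pr_v(x)\subseteq F_i\quad\text{if some geodesic from $x$ to $y$ avoids $v$.}
\end{equation}
This applies when $x=y$, so in particular $\pr_v(x)$ is finite.

\begin{proof}[Proof of Theorem~\ref{thm:C}]
The first inequality is (F2). For the second, let $C>\max_i\Lambda(H_i)$, and fix $f$ and $R$ from Proposition~\ref{prop:cutoff}. Fix also an integer $N$ and finite symmetric sets $K_{i,0}$ with $F_i\subseteq K_{i,0}\subseteq H_i$.

\emph{Step 1: the multiplier.} For $n=1,\dots,N$ choose successively
\begin{itemize}
\item $u_{i,n}\in C_0(H_i)$, finitely supported if $\Lambda=\Lambda_\WA$, with $\|u_{i,n}\|_{B_2}\leq C$ and $u_{i,n}=1$ on $K_{i,n-1}K_{i,n-1}$;
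\item a finite symmetric set $L_{i,n}\subseteq H_i$ containing $e$, outside which $|u_{i,n}|\leq2^{-|K_{i,n-1}|}/N$;
\item a finite symmetric set $K_{i,n}\subseteq H_i$ containing $K_{i,n-1}L_{i,n}F_i$.
\end{itemize}
For $v\in G/H_i$, let $k_{v,n}(x,y)$ be the average of $u_{i,n}(b^{-1}a)$ over $a\in\pr_v(x)$ and $b\in\pr_v(y)$. Averaging a factorization of $u_{i,n}$ shows that $\|k_{v,n}\|_S\leq C$. By \eqref{eq:angle}, $k_{v,n}(x,y)=1$ if some geodesic from $x$ to $y$ avoids $v$, and also if $\pr_v(x)=\pr_v(y)$. Put
$$
k_v=\frac1N\sum_{n=1}^Nk_{v,n},\qquad U=\prod_vk_v,\qquad u(x)=f(|x|)U(x,e).
$$
At most $d(x,y)$ factors of $U(x,y)$ differ from $1$. The kernel $U$ is left-invariant, so $u(y^{-1}x)=f(d(x,y))U(x,y)$. Given a finite subset of $G$, we have $u(x)=f(|x|)$ on it as soon as the sets $K_{i,0}$ are large enough, whatever $N$ is.

\emph{Step 2: decay.} Suppose that $f$ is supported in $[0,J]$ and that $|u(x)|>\eta\geq0$. Then $|x|\leq J$, and $|k_v(x,e)|>\eta C^{-J}$ for every $v$. Let $D_i$ be the subset of $H_i$ on which $|N^{-1}\sum_nu_{i,n}|>\eta C^{-J}$. For $v\in G/H_i$, the set $\pr_v(e)^{-1}\pr_v(x)$ meets $D_i$, so it is contained in $F_iD_iF_i$. Following a geodesic from $e$ to $x$, we see that $x$ is a product of at most $J$ elements of $\Sigma\cup\bigcup_iF_iD_iF_i$. This set is finite if $\eta>0$, and also if $\eta=0$ and $\Lambda=\Lambda_\WA$. Thus $u\in C_0(G)$, and $u$ is finitely supported if $\Lambda=\Lambda_\WA$.

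\emph{Step 3: a block diagonal model.} For $v\in G/H_i$ pick $g_v\in\pr_v(e)$ and put
$$
Y_{v,n}=\{x\in G\mid\pr_v(x)\subseteq g_vK_{i,n}\}.
$$
These sets increase with $n$, and $k_{v,n}=1$ on $Y_{v,n-1}\times Y_{v,n-1}$. By \eqref{eq:angle},
\begin{equation}\label{eq:through}
x\notin Y_{v,0}\quad\Longrightarrow\quad\text{every geodesic from $e$ to $x$ contains $v$.}
\end{equation}
Let $k'_{v,n}(x,y)$ be $0$ if exactly one of $x,y$ lies in $Y_{v,n-1}$, and $k_{v,n}(x,y)$ otherwise. Put $k_v'=N^{-1}\sum_nk'_{v,n}$. The difference $k_{v,n}-k'_{v,n}$ is the sum of the restrictions of $k_{v,n}$ to the rectangles
$$
(Y_{v,n}\setminus Y_{v,n-1})\times Y_{v,n-1},\qquad(G\setminus Y_{v,n})\times Y_{v,n-1}
$$
and their transposes. As $n$ varies, the rectangles of the first kind have disjoint sets of rows, so together they contribute a kernel of norm at most $C\sqrt N$.

If $(x,y)$ lies in the second rectangle, take $a_0\in\pr_v(x)\setminus g_vK_{i,n}$. For $a\in\pr_v(x)$ and $b\in\pr_v(y)$,
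$$
g_v^{-1}a_0=(g_v^{-1}b)(b^{-1}a)(a^{-1}a_0)\in K_{i,n-1}(b^{-1}a)F_i,
$$
so $b^{-1}a\notin L_{i,n}$. On this rectangle $k_{v,n}$ has at most $2^{|K_{i,n-1}|}$ distinct columns, and hence norm at most $1/N$. The transposes are treated in the same way. Therefore
\begin{equation}\label{eq:model}
\|k_v-k_v'\|_S\leq\epsilon_N:=2C/\sqrt N+2/N.
\end{equation}

\emph{Step 4: the norm.} Let $Y\subseteq\mc B_R$ be finite with $e\in Y$, and let $\mc V$ be the set of cone vertices $v$ with $Y\not\subseteq Y_{v,0}$. By \eqref{eq:through}, $\mc V$ is finite and $|v|\leq R$ for $v\in\mc V$. On $Y\times Y$ we have $U=\prod_{v\in\mc V}k_v$.

We claim that $\|\prod_{v\in\mc V}k_v'\|_S\leq C$. This kernel is the average of the kernels $\prod_{v\in\mc V}k'_{v,n_v}$ over all choices of $(n_v)_{v\in\mc V}$. Fix one choice, and put
$$
Z(x)=\{v\in\mc V\mid x\notin Y_{v,n_v-1}\}.
$$
The product vanishes unless $Z(x)=Z(y)$. On the block where $Z(x)=Z(y)=Z$, it equals $\prod_{v\in Z}k_{v,n_v}$. If $Z$ is empty, this is $1$. Otherwise, by \eqref{eq:through}, all of $Z$ lies on every geodesic from $e$ to $x$ or $y$. Let $w\in Z$ be farthest from $e$. For any other $v\in Z$, the geodesics from $v$ to $x$ are exactly the concatenations of a geodesic from $v$ to $w$ with one from $w$ to $x$, and likewise for $y$. Hence $\pr_v(x)=\pr_v(y)$ and $k_{v,n_v}(x,y)=1$. The block is thus a restriction of the single kernel $k_{w,n_w}$, which proves the claim.

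By Lemma~\ref{lem:projection}~(2) and \eqref{eq:model}, we can apply Lemma~\ref{lem:perturb} with $m=m(3R)$ once $\epsilon_N\leq1$. As $Y$ was arbitrary, Proposition~\ref{prop:cutoff} gives
$$
\|u\|_{B_2}\leq\kappa\Big(C+2\epsilon_N\big(3(C+1)^2\big)^{m(3R)}\Big).
$$
Choosing first $f$, then the sets $K_{i,0}$, and finally $N$, we conclude that $\Lambda(G)\leq\kappa C$.
\end{proof}

\section{Examples}\label{sec:examples}

For $n\geq2$ let $G_n$ be a cocompact lattice in $\Sp(1,n)$. Then $\Lambda_\WA(G_n)=\Lambda_\WH(G_n)=2n-1$ by \cite{CH}, \cite{HK} and \cite[Theorem~A]{K}. Since $G_n$ is hyperbolic relative to the trivial subgroup, no universal constant can replace $\kappa$ in Theorem~\ref{thm:C}.

By Theorem~\ref{thm:A}, both constants equal $3$ for the free product of infinitely many copies of $G_2$, and both equal $9$ for $(G_2\times G_2)*\Z$.

The group $H=\Z/2\wr\mathbb F_2$ has $\Lambda_\WH(H)=1$ and is not weakly amenable (see \cite[Section~1]{K}). Hence the $\mathrm{II}_1$ factors $L(G_n*H)$ have the pairwise different weak Haagerup constants $2n-1$. None of them is weakly amenable, and none has the Haagerup property, because $G_n$ is an infinite group with property~(T).

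\appendix

\section{Normalization tricks}

We use the notation of Section~\ref{sec:admissible}. Our aim is to make the approximating maps unital, state-preserving and uniformly bounded on $\mc H$ without changing the constant.

\begin{lem}\label{lem:density}
For each positive $\psi\in M_*$ there is a contraction $c\in M$ such that $\psi(c^*xc)\leq\phi(x)$ for $x\geq0$ and $\|c\Omega-\Omega\|^2\leq\|\psi-\phi\|$.
\end{lem}

\begin{proof}
The functional $\psi'=\phi+|\psi-\phi|$ dominates both $\phi$ and $\psi$. Let $\xi$ be its vector in the natural cone, so that $\|\xi-\Omega\|^2\leq\|\psi'-\phi\|=\|\psi-\phi\|$ by \cite[Theorem~IX.1.2]{T}. The map $a\xi\mapsto a\Omega$ extends to a contraction $c'\in M'$. With $J$ the modular conjugation, $c=Jc'J\in M$ satisfies $c\xi=\Omega$. Thus $\psi'(c^*xc)=\phi(x)$ and $\|c\Omega-\Omega\|\leq\|\Omega-\xi\|$.
\end{proof}

If $\|\psi-\phi\|\to0$, then $c\to1$ strongly, and hence $\omega(c^*\cdot c)\to\omega$ in norm for all $\omega\in M_*$.

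\begin{lem}\label{lem:normalize}
If $\Lambda(M)<C$, there is a net of unital, $\phi$-preserving maps $T_\alpha\in\mc C(M)$ such that $\|T_\alpha\|_\cb\leq C$, $\sup_\alpha\|\tilde T_\alpha\|<\infty$, $\tilde T_\alpha\to1$ $*$-strongly, and $\|\omega\circ T_\alpha-\omega\|\to0$ for all $\omega\in M_*$.
\end{lem}

\begin{proof}
Fix $\Lambda(M)<C_0<C$, and take a net as in the definition of $\Lambda(M)$ with bound $C_0$. Replacing each $T$ by $a\mapsto\frac12(T(a)+T(a^*)^*)$, we may assume that the maps preserve adjoints.

\emph{Step 1: a bound on $\mc H$.} If $\Lambda=\Lambda_\WH$, we already have $\|\tilde T\|\leq C_0$. Suppose $\Lambda=\Lambda_\WA$. Passing to convex combinations, we may assume that $\omega\circ T\to\omega$ in norm for all $\omega\in M_*$. Given $N$, choose maps $T_1,\dots,T_N$ from any prescribed tail of the net, and finite rank projections $P=p_0\leq\dots\leq p_N$, such that $T_n(M)\Omega\subseteq p_n\mc H$ and
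$$
F_n=p_{n-1}(T_n-\id)(\cdot)p_{n-1}
$$
satisfies $\|F_n\|_\cb\leq1/N$. Then
$$
T_n(a)\Omega=p_{n-1}a\Omega+F_n(a)\Omega+(p_n-p_{n-1})T_n(a)\Omega.
$$
If $T$ and $F$ denote the averages over $n$, orthogonality gives
$$
\|T(a)\Omega\|^2\leq3\Big(\phi(a^*a)+\|F(a)\Omega\|^2+N^{-2}\sum_n\|T_n(a)\Omega\|^2\Big).
$$
For any normal completely bounded $K$, the relation $K\prec\|K\|_\cb1$ gives a positive $\omega\in M_*$ with $\|\omega\|\leq\|K\|_\cb^2$ and $\|K(a)\Omega\|^2\leq\omega(a^*a)$. Hence $\|T(a)\Omega\|^2\leq3\psi(a^*a)$ for a positive $\psi\in M_*$ with $\|\psi-\phi\|\leq N^{-2}+C_0^2/N$. With $c$ from Lemma~\ref{lem:density},
$$
\|T(c^*ac)\Omega\|^2\leq3\psi(c^*a^*ac)\leq3\|a\Omega\|^2.
$$
The maps $T(c^*\cdot c)$ tend to $\id$ as $N\to\infty$ and the tail advances.

In both cases we now have a net in $\mc C(M)$ tending point-ultraweakly to $\id$, with $\|T\|_\cb\leq C_0$ and $\|\tilde T\|\leq b:=\max\{C_0,\sqrt3\}$.

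\emph{Step 2: the value at $1$.} Let $\mc D$ be the convex set of all $T\in\mc C(M)$ with $\|T\|_\cb\leq C_0$ and $\|\tilde T\|\leq b+1$. Let $\sigma_1,\dots,\sigma_k$ be positive singular functionals on $M$. By \cite[Theorem~III.3.8]{T} and a maximality argument, there is a net of projections $q\nearrow1$ in $M$ with $\sum_j\sigma_j(q)=0$. For $T$ from Step~1 put
$$
T'(a)=
\begin{cases}
qT(qaq)q+\phi(q^\perp)^{-1}\phi(q^\perp a)\,q^\perp&\text{if }\Lambda=\Lambda_\WH,\\
qc^*T(a)cq+\phi(a)\,q^\perp&\text{if }\Lambda=\Lambda_\WA.
\end{cases}
$$
Here the second summand is omitted if $q=1$, and $c$ is given by Lemma~\ref{lem:density} for $\psi=\phi(q\cdot q)$. In particular $\|qc^*T(a)cq\Omega\|\leq\|T(a)\Omega\|$. The two summands take values in orthogonal corners, so $T'\in\mc D$ in both cases. Moreover $T'(1)-1\in qMq$, so this element is annihilated by every $\sigma_j$. Letting first $T\to\id$ and then $q\to1$, we have $T'\to\id$ point-ultraweakly.

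The dual $M^*$ is spanned by $M_*$ and the positive singular functionals. We therefore obtain a net in $\mc D$ that tends point-ultraweakly to $\id$ and satisfies $T(1)\to1$ in $\sigma(M,M^*)$. Along this net $\omega\circ T\to\omega$, $\tilde T\xi\to\xi$ and $\tilde T^*\xi\to\xi$ weakly, for $\omega\in M_*$ and $\xi\in\mc H$. By Mazur's theorem we may pass to convex combinations for which all four convergences hold in norm.

\emph{Step 3.} Let $E(a)=\phi(a)1$, and replace $T$ by $E+(\id-E)T(\id-E)$. This map belongs to $\mc C(M)$, is unital and $\phi$-preserving, and extends to $P+P^\perp\tilde TP^\perp$ on $\mc H$. It differs from $T$ by $(E-ET)+(\id-E)(E-TE)$, whose completely bounded norm is at most
$$
\|\phi-\phi\circ T\|+2\|1-T(1)\|\to0.
$$
A tail of the new net has all the required properties.
\end{proof}

\section{Fine hyperbolic graphs}

Let $X$ be the graph of Section~\ref{sec:relhyp}. The first two lemmas are standard consequences of fineness (compare \cite{Bow}), and the third adapts the construction of \cite{O} to fine graphs.

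Write $(x|y)_z=\frac12(d(x,z)+d(y,z)-d(x,y))$. By hyperbolicity we can fix an integer $\delta\geq1$ with two properties. Each vertex on a side of a geodesic triangle is within $\delta$ of a vertex on one of the other sides, and
\begin{equation}\label{eq:gromov}
(x|y)_z\leq d(z,\gamma)\leq(x|y)_z+\delta
\end{equation}
for every geodesic $\gamma$ from $x$ to $y$. A path is \emph{simple} if it repeats no vertex.

\begin{lem}\label{lem:fine}
For each $L$ there is $m(L)$ such that, for any two vertices, the simple paths of length at most $L$ between them contain at most $m(L)$ vertices in total.
\end{lem}

\begin{proof}
There are finitely many $G$-orbits of edges, so for some $b$ every edge lies in at most $b$ circuits of length at most $2L$. Fix one of the paths, say $\gamma$. A vertex outside $\gamma$ on another such path lies on a subpath meeting $\gamma$ exactly in its two endpoints. It thus lies on a circuit of length at most $2L$ that shares an edge with $\gamma$. So $m(L)=L+1+2L^2b$ works.
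\end{proof}

\begin{lem}\label{lem:projection}
\mbox{}
\begin{enumerate}
\item There are finite symmetric sets $F_i\subseteq H_i$ containing $e$ that satisfy \eqref{eq:angle}.
\item If $x\in\mc B_R$, then at most $m(3R)$ cone vertices $v$ with $|v|\leq R$ satisfy $\pr_v(x)\neq\pr_v(e)$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Let $\gamma$ be a geodesic from $x$ to $y$ avoiding $v$. Let $\alpha$ and $\beta$ be geodesics from $v$ to $x$ and $y$, with second vertices $a$ and $b$. Let $x'\in\alpha$ be at distance $\min\{\delta+1,d(v,x)\}$ from $v$. Then $x'$ is joined to some $x''\in\beta\cup\gamma$ by a path of length at most $\delta$ avoiding $v$, where we take $x''=x$ if $x'=x$. Define $y'\in\beta$ and $y''\in\alpha\cup\gamma$ likewise. Both $x''$ and $y''$ are within $2\delta+1$ of $v$.

If $x''\in\beta$, go from $a$ through $x'$ and $x''$ to $b$. If $y''\in\alpha$, proceed symmetrically. Otherwise go from $a$ through $x',x'',y'',y'$ to $b$, using $\gamma$ in the middle. In each case we get a path from $a$ to $b$ of length at most $8\delta+2$ that avoids $v$. Translating by $b^{-1}$, we see that either $a=b$, or $b^{-1}a$ lies on a circuit of length at most $8\delta+4$ through the edge $\{e,H_i\}$. By fineness there are finitely many such elements.

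(2) Suppose $a\in\pr_v(x)\setminus\pr_v(e)$. A geodesic from $v$ through $a$ to $x$ and a geodesic from $v$ to $e$ meet only in $v$, since switching at another common vertex would give $a\in\pr_v(e)$. So $v$ lies on a simple path from $e$ to $x$ of length at most $3R$. The same holds if $\pr_v(e)\setminus\pr_v(x)\neq\emptyset$. Now apply Lemma~\ref{lem:fine}.
\end{proof}

\begin{lem}\label{lem:sets}
There are integers $c,m$ and sets $A_t(x),B_t(x)\subseteq X\times\Z$ with at most $m$ elements, for $t\in\Z$ and $x\in G$, such that
\begin{enumerate}
\item $A_t(x)\cap B_t(y)\neq\emptyset$ if and only if $|x|+|y|-d(x,y)\geq t$;
\item if $(w,i)\in A_t(x)\cup B_t(x)$, then $d(x,w)\leq|x|-t/2+c$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $c=2\delta$, and let $N(x)$ be the set of vertices on simple paths from $e$ to $x$ of length at most $|x|+c$. For $w\in N(x)$ the number $h_x(w)=|x|-d(x,w)$ satisfies
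\begin{equation}\label{eq:height}
|w|-c\leq h_x(w)\leq|w|.
\end{equation}

We first bound the number of $w\in N(x)$ with $|w|=j$, uniformly in $x$ and $j$. Fix a geodesic $\gamma$ from $e$ to $x$, and let $\beta$ be a path through $w$ as in the definition of $N(x)$. By \eqref{eq:gromov}, every vertex of $\beta$ is within $c$ of $\gamma$. Also, the length of any subpath of $\beta$ exceeds the distance between its endpoints by at most $c$.

Follow $\beta$ from $w$ for $3c+1$ steps in each direction, stopping earlier if an endpoint is reached. Call the resulting vertices $w_+$ and $w_-$, and continue from them to $\gamma$ along shortest paths $\sigma_+$ and $\sigma_-$. If $\sigma_+$ is nontrivial, then $w_+$ is at distance at least $2c+1$ from the part of $\beta$ between $w_-$ and $w$. So $\sigma_+$ misses both this part and $\sigma_-$. The same holds with the signs reversed. Hence the two paths from $w$ to $\gamma$ meet only in $w$. Erasing loops, we find a simple path through $w$ of length at most $8c+2$, whose endpoints lie on $\gamma$ at distances from $e$ within $4c+1$ of $j$. By Lemma~\ref{lem:fine} there are at most $(8c+3)^2m(8c+2)$ such $w$.

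For $t\leq0$ take $A_t(x)=B_t(x)=\{(e,0)\}$, which satisfies (1) and (2). For $t\geq1$ let $N_t(x)$ be the set of $w\in N(x)$ with $t/2\leq|w|\leq t/2+c+1$, and put
\begin{align*}
A_t(x)&=\{(w,h_x(w))\mid w\in N_t(x)\},\\
B_t(x)&=\{(w,i)\mid w\in N_t(x),\ t-h_x(w)\leq i\leq|w|\}.
\end{align*}
There are at most $2c+3$ values of $i$ for each $w$, so these sets have uniformly bounded size. Property (2) follows from \eqref{eq:height}. The sets $A_t(x)$ and $B_t(y)$ meet exactly when
\begin{equation}\label{eq:meet}
h_x(w)+h_y(w)\geq t\quad\text{for some }w\in N_t(x)\cap N_t(y).
\end{equation}
By the triangle inequality, this implies $|x|+|y|-d(x,y)\geq t$.

Conversely, suppose $2(x|y)_e\geq t$. Let $z$ be a vertex closest to $e$ on a geodesic $[x,y]$, and choose a geodesic $[e,z]$. The paths $[e,z][z,x]$ and $[e,z][z,y]$ are simple. Their lengths exceed $|x|$ and $|y|$ by nonnegative amounts whose sum is $2|z|-2(x|y)_e\leq c$. Hence $[e,z]\subseteq N(x)\cap N(y)$, and $|z|\geq t/2$ by \eqref{eq:gromov}. If $|z|\leq t/2+c+1$, then $w=z$ satisfies \eqref{eq:meet}. Otherwise, by \eqref{eq:height}, the vertex $w\in[e,z]$ with $|w|=\lceil t/2\rceil+c$ does.
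\end{proof}

\begin{thebibliography}{99}

\bibitem{Ar} C.~Arhancet, \emph{Multiplicativity of the weak Haagerup constant}, arXiv:2609.35211.

\bibitem{Arv} W.~Arveson, \emph{Notes on extensions of $C^*$-algebras}, Duke Math. J. \textbf{44} (1977).

\bibitem{Bor} M.~Borst, \emph{The CCAP for graph products of operator algebras}, arXiv:2211.07323.

\bibitem{Bow} B.~H.~Bowditch, \emph{Relatively hyperbolic groups}, Internat. J. Algebra Comput. \textbf{22} (2012).

\bibitem{BP} M.~Bo\.zejko and M.~A.~Picardello, \emph{Weakly amenable groups and amalgamated products}, Proc. Amer. Math. Soc. \textbf{117} (1993).

\bibitem{BO} N.~P.~Brown and N.~Ozawa, \emph{$C^*$-algebras and finite-dimensional approximations}, Grad. Stud. Math. 88, Amer. Math. Soc., 2008.

\bibitem{CF} M.~Caspers and P.~Fima, \emph{Graph products of operator algebras}, J. Noncommut. Geom. \textbf{11} (2017); numbering as in arXiv:1411.2799.

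\bibitem{CH} M.~Cowling and U.~Haagerup, \emph{Completely bounded multipliers of the Fourier algebra of a simple Lie group of real rank one}, Invent. Math. \textbf{96} (1989).

\bibitem{DG} S.~Das and P.~S.~Ghosh, \emph{Stability of the weak Haagerup property under graph products}, arXiv:2602.03577.

\bibitem{GRT} E.~Guentner, E.~Reckwerdt and R.~Tessera, \emph{Proper actions and weak amenability of classical relatively hyperbolic groups}, Ann. Inst. Fourier \textbf{76} (2026).

\bibitem{H} U.~Haagerup, \emph{An example of a nonnuclear $C^*$-algebra, which has the metric approximation property}, Invent. Math. \textbf{50} (1979).

\bibitem{HK} U.~Haagerup and S.~Knudby, \emph{The weak Haagerup property II: Examples}, Int. Math. Res. Not. (2015).

\bibitem{HSS} U.~Haagerup, T.~Steenstrup and R.~Szwarc, \emph{Schur multipliers and spherical functions on homogeneous trees}, Internat. J. Math. \textbf{21} (2010).

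\bibitem{Hr} G.~C.~Hruska, \emph{Relative hyperbolicity and relative quasiconvexity for countable groups}, Algebr. Geom. Topol. \textbf{10} (2010).

\bibitem{K} S.~Knudby, \emph{The weak Haagerup property}, Trans. Amer. Math. Soc. \textbf{368} (2016); arXiv:1401.7541.

\bibitem{O} N.~Ozawa, \emph{Weak amenability of hyperbolic groups}, Groups Geom. Dyn. \textbf{2} (2008).

\bibitem{Re} E.~Reckwerdt, \emph{Weak amenability is stable under graph products}, J. Lond. Math. Soc. \textbf{96} (2017).

\bibitem{RX} \'E.~Ricard and Q.~Xu, \emph{Khintchine type inequalities for reduced free products and applications}, J. Reine Angew. Math. \textbf{599} (2006).

\bibitem{SS} A.~M.~Sinclair and R.~R.~Smith, \emph{The Haagerup invariant for von Neumann algebras}, Amer. J. Math. \textbf{117} (1995).

\bibitem{T} M.~Takesaki, \emph{Theory of operator algebras I, II}, Springer, 2002, 2003.

\bibitem{V1} I.~Vergara, \emph{Weak amenability of free products of hyperbolic and amenable groups}, arXiv:2110.09289.

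\bibitem{V2} I.~Vergara, \emph{An invitation to weak amenability, after Cowling and Haagerup}, arXiv:2404.05513.

\end{thebibliography}

\end{document}
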